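\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\col}{\mathsf{c}}
\newcommand{\Wodd}{W^{\mathrm{odd}}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}

\title[Connected webs and Calabi--Yau periods]{Connected webs, the soft anomalous dimension, and Calabi--Yau periods}
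\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exponent of a correlator of Wilson lines is a sum of webs. Its poles determine the soft anomalous dimension, which governs the infrared singularities of gauge theory amplitudes. Through three loops this quantity is polylogarithmic in every case that has been computed. We prove that it is not polylogarithmic in general.

To each tree with $m$ internal vertices, all of degree four, we attach a family of Calabi--Yau varieties of dimension $3m$ with full symplectic or orthogonal monodromy. We show that the Picard--Fuchs system of such a family occurs in the differential equations of the $(2m+1)$-loop soft anomalous dimension of $2m+2$ massive lines, after all diagrams have been summed. Consequently that function cannot be written using algebraic operations, exponentials, iterated integrals and periods of varieties of dimension less than $3m$. In particular, the three-loop soft anomalous dimension of four heavy quarks involves a Calabi--Yau threefold, and cannot be expressed by multiple polylogarithms, by their analogues on curves of any genus, or by iterated integrals of K3 periods.
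\end{abstract}

\section{Introduction}

This paper is about the webs that join several Wilson lines by a single tree of gluons. Dukes, Gardi, Steingr\'imsson and White \cite{DGSW} introduced web worlds and studied their mixing matrices in order to understand the exponent of an Eikonal amplitude. They treated single gluon exchanges, and left diagrams with three- and four-gluon vertices for later. Our webs lie at the opposite extreme. Each has one endpoint on every line, so its mixing matrix is $(1)$ and all the difficulty is in its integral. We use them to decide what kind of function the exponent can be. The background is as follows.

\begin{itemize}
\item The soft singularities of an amplitude with $n$ massive coloured partons are those of a correlator of $n$ Wilson lines, which are rays with directions $v_1,\ldots,v_n$. They are encoded in the \emph{soft anomalous dimension} $\Gamma=\sum_k\alpha_s^k\Gamma^{(k)}$. This is a matrix in colour space that depends on the angles between the rays. Computing it is the purpose of the theory of webs \cite{GSW1,GSW2}.
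\item At two loops $\Gamma$ is known, and is polylogarithmic \cite{FNPY}. At three loops it is known for massless partons \cite{ADG} and for one massive parton with any number of massless ones \cite{GZ}. It is again polylogarithmic, as are the multiple gluon exchange webs computed in \cite{Ga,FGHMW}.
\item With several massive partons, the multi-line part of $\Gamma^{(3)}$ is unknown. Two recent papers \cite{GLM,HM} recover the one-mass result from a polylogarithmic ansatz, and propose their methods as routes to more masses. Any such bootstrap must start from the right space of functions.
\end{itemize}

Our main result, Theorem~\ref{main}, gives a lower bound on that space at every odd loop order. For four massive lines, $\Gamma^{(3)}$ involves the periods of the Calabi--Yau threefolds
\begin{equation}\label{octic}
y^2=\prod_{i=1}^4\bigl(x\cdot x-(x\cdot v_i)^2\bigr),\qquad x\in\PP^3,
\end{equation}
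and no formula built from curves and surfaces can represent it. Thus no polylogarithmic ansatz can succeed for four masses, whatever its alphabet. For $2m+2$ lines at $2m+1$ loops, varieties of dimension $3m$ are needed. These statements concern the sum of all diagrams and counterterms, and do not depend on the matter content of the theory.

Calabi--Yau varieties of unbounded dimension are known to occur in individual Feynman integrals \cite{BHM,DKL}, and a threefold occurs in black hole scattering \cite{FMW}. Finding a variety in an integrand does not settle our question, for three reasons. The integration cycle might not detect the variety. Its contribution might cancel between diagrams. And its periods might be expressible through simpler varieties. We exclude these possibilities in turn. To our knowledge no such result was known for the soft anomalous dimension.

Several ideas come from earlier work. The radial description of Wilson lines is from \cite{CSSS}. Laplacians are used to collapse propagators in \cite{DFR}, and He and Mo \cite{HM} apply this idea to $\Gamma^{(3)}$. Our light-ray configurations are Landau singularities of the `bulk-point' kind, whose coefficients are known in the physics literature to be flat-space amplitudes \cite{GGP,MSZ}. The microlocal study of Landau singularities goes back to Sato, Kashiwara and their collaborators; see \cite{SMJO}. The last step of the proof adapts a Hodge-theoretic argument of Deligne \cite[\S7]{DeK3} and Schoen \cite{Sch}, and a Galois-theoretic one of Singer \cite{Si}.

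Section~2 defines the connected webs and states the main theorem. It also isolates the two standard facts of perturbation theory that we use; the rest of the paper concerns explicitly defined distributions. Section~3 studies light-ray configurations, and Section~4 recalls the tools needed to localise at one of them. Section~5 shows that a scalar web is singular there, and Section~6 shows that the singularity survives the sum over all diagrams. Section~7 identifies the Calabi--Yau system that carries the singularity. Section~8 completes the proof, and Section~9 lists what remains open.

\section{Connected webs}

Let $Q=\{x\in\C^4:x\cdot x=1\}$, whose real points form the sphere $S^3$. The directions $v=(v_1,\ldots,v_n)$ range over $V=Q^n$. The \emph{Euclidean region} $V_E$ is the connected set of real $v$ with distinct entries. Write $K=\C(V)$, and let $\D$ be the ring of algebraic differential operators on $V$.

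For a variable $x_a\in Q$, let $L_a$ be the bivector of rotation generators $L_a^{\alpha\beta}=x_a^\alpha\partial^\beta-x_a^\beta\partial^\alpha$. The square of a bivector $M$ is $M^2=\sum_{\alpha<\beta}(M^{\alpha\beta})^2$. Thus $L_a^2$ is the Laplacian of $S^3$, and $\nabla^\beta=\sum_\alpha x_a^\alpha L_a^{\alpha\beta}$ is the gradient. We put $x_i=v_i$ and $L_I=\sum_{i\in I}L_i$ for $I\subseteq[n]=\{1,\ldots,n\}$. For $x,z\in S^3$ with $x\cdot z=\cos\theta$ let
$$G(x,z)=\frac{\pi-\theta}{4\pi^2\sin\theta},\qquad \phi(x,z)=\frac1{\sin\theta}.$$
These kernels satisfy
\begin{equation}\label{green}
(1-L^2)G=\delta(x,z),\qquad G(x,z)+G(x,-z)=\frac{\phi(x,z)}{4\pi}.
\end{equation}

\begin{definition}
A \emph{tree} has leaves $1,\ldots,n$ and internal vertices of degree at least three. For an oriented edge $e=(a,b)$, let $\bar e=(b,a)$, and let $I_e$ be the set of leaves on the side of $b$. The sets $I_e$ for the edges $e$ leaving $a$ are the \emph{branches} at $a$. A tree is \emph{cubic} or \emph{quartic} if all its internal vertices have degree three or four, respectively. It \emph{refines} the trees obtained from it by contracting internal edges.
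\end{definition}

Two subsets of $[n]$ \emph{cross} if they and their complements have four non-empty intersections. Two trees have a common refinement exactly when no set $I_e$ of one crosses a set $I_e$ of the other. A quartic tree with $m$ internal vertices has $2m+2$ leaves and $3m+1$ edges.

Give each vertex $a$ of a tree a variable $x_a$. Identify $Q$ with $SL_2(\C)$ and $S^3$ with $SU(2)$. One vertex variable and the edge variables $x_a^{-1}x_b$ are then global coordinates. So a product of rotation-invariant kernels over the edges is a tensor product of distributions. It may be differentiated and integrated freely.

\begin{definition}\label{rules}
Let $f^{c_1c_2c_3}$ be the structure constants of the gauge group, and let $\bT_i^c$ be its generators on line $i$. The \emph{connected web} $W_n$ is the sum, over all trees with internal degrees three and four, of the integral over $x_a\in S^3$ ($a$ internal) of the following product. Each edge carries $G(x_a,x_b)$ and contracts a vector index $\alpha$ and a colour index $c$. Leaf $i$ carries $v_i^\alpha\bT_i^c$. A vertex of degree three or four carries, respectively,
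\begin{gather*}
f^{c_1c_2c_3}\bigl(\delta^{\alpha_1\alpha_2}(\nabla_1-\nabla_2)^{\alpha_3}+\text{cyclic}\bigr),\\
-f^{c_1c_2c}f^{c_3c_4c}\bigl(\delta^{\alpha_1\alpha_3}\delta^{\alpha_2\alpha_4}-\delta^{\alpha_1\alpha_4}\delta^{\alpha_2\alpha_3}\bigr)+\text{the two other pairings},
\end{gather*}
where $\nabla_j$ differentiates the $j$th incident edge at that vertex.
\end{definition}

A cubic tree $\tau$ has a \emph{colour factor} $\col(\tau)$, defined up to sign, made of one $f$ for each internal vertex and one $\bT_i$ for each leaf. The web $W_n$ is a combination of these with scalar coefficients.

We define $\Gamma$ as in \cite{GSW1}: in Feynman gauge, by minimal subtraction, with an infrared regulator on the lines. We use two standard facts.
\begin{enumerate}
\item[(P1)] $\Gamma^{(k)}$ is a non-zero multiple of the simple pole of the sum of the diagrams of order $\alpha_s^k$, plus a linear combination of products of Laurent coefficients of lower-order diagrams. The orders in each product add up to at most $k$. See \cite{GSW1} and \cite[\S2.1]{FGHMW}.
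\item[(P2)] A gluon tree attached once to each line has no subdivergences. The coefficient of its pole is, up to a constant depending only on the order, its four-dimensional integral modulo dilations. See \cite{ADG}.
\end{enumerate}
The sum of the integrals in (P2) is a non-zero multiple of $W_n$. Indeed, the fields built from the rays by tree diagrams have the form $A(rx)=a(x)/r$ with $x\in S^3$. On such fields the action is $\int dr/r$ times an action on $S^3$, in which $-\Box$ becomes $1-L^2$ and $\partial$ becomes $\nabla-x$. The terms $-x$ cancel in the cubic vertex, and Definition~\ref{rules} results.

\begin{definition}
A distribution $R$ on an open subset of $V_E$ is \emph{split} if $(v_j\wedge L_I)R=0$ for some non-empty $I$ and some $j\notin I$ with $I\cup\{j\}\ne[n]$. This says that $R$ is invariant when the lines in $I$ are rotated together about line $j$.
\end{definition}

\begin{lemma}\label{split}
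For $n\ge4$ lines, $\Gamma^{(n-1)}$ is a non-zero multiple of $W_n$ plus finitely many split terms.
\end{lemma}

\begin{proof}
Consider a diagram or a product of diagrams in (P1). Delete the Wilson lines and call the remaining components \emph{pieces}. A piece that touches a set $S$ of lines has positive order, and order at least $|S|-1$. Equality holds only for a tree attached once to each line of $S$. So a piece that touches all $n$ lines is the only piece, and these terms give $W_n$ by (P2).

Otherwise form the bipartite incidence graph of pieces and lines. If it is disconnected, let $I$ be the set of lines in a component with the fewest lines, and take any $j\notin I$. If it is connected, the inequality $\sum(|S|-1)\le n-1$ forces it to be a tree in which every piece touches at least two lines. There are at least two pieces, so some line $j$ lies in two of them. Let $I$ be the set of lines in one component left by deleting $j$. In both cases each piece lies within $I\cup\{j\}$ or avoids $I$. The term depends only on angles between lines that share a piece, so it is split.
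\end{proof}

We now say what is meant by a formula that uses only varieties of a given dimension.

\begin{definition}\label{built}
A function is \emph{built in dimension $d$} if, on some non-empty open set, it agrees with an element of a field $K_r$ of the following kind. The fields $K\subseteq K_1\subseteq\cdots\subseteq K_r$ consist of meromorphic functions on a small ball in $V$, and:
\begin{enumerate}
\item[(i)] $K_1$ is generated over $K$ by all the periods of a smooth projective family over a Zariski open subset of $V$, whose fibres have dimension at most $d$ and may be disconnected;
\item[(ii)] for $i\ge1$ we have $K_{i+1}=K_i(z)$, where $z$ is algebraic over $K_i$, or $dz$ or $dz/z$ has coefficients in $K_i$.
\end{enumerate}
\end{definition}

\begin{example}
Multiple polylogarithms with algebraic arguments are built in dimension $0$. Elliptic polylogarithms, iterated integrals of modular forms, and iterated integrals on curves of any genus are built in dimension $1$. Iterated integrals of periods of K3 or other surfaces are built in dimension $2$. The parameters of the varieties may be arbitrary algebraic functions of $v$, since conjugate families can be combined into one. Division by periods is allowed.
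\end{example}

\begin{definition}
Let $T$ be a quartic tree with $m$ internal vertices. For $e=(a,b)$ put $q_e=(x_a\cdot x_a)(x_b\cdot x_b)-(x_a\cdot x_b)^2$. Let $X_v$ be the double cover
$$y^2=\prod_e q_e$$
of $(\PP^3)^m$, with one factor $\PP^3$ for each internal vertex. Let $\omega=\prod_a\Omega_a/y$, where $\Omega_a$ is the standard projective $3$-form in $x_a$. For $m=1$ the variety is \eqref{octic}.
\end{definition}

We show in Section~7 that $X_v$ is a Calabi--Yau variety for general $v$, and that $\omega$ generates an irreducible Picard--Fuchs system. We write $\cS_T$ for the simple $\D$-module that extends this system to $V$.

\begin{theorem}\label{main}
Let $m\ge1$ and $n=2m+2$. Let $\lambda$ be a linear functional on colour operators, for example a matrix element, that does not vanish on all the $\col(\tau)$. On a non-empty open set $O\subseteq V_E$, let $F$ be the sum of $\lambda(W_n)$ and finitely many split terms.
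\begin{enumerate}
\item[(i)] There are a quartic tree $T$ and an operator $A\in\D$ such that the module $\D AF$ is holonomic and has $\cS_T$ as a composition factor.
\item[(ii)] $F$ is not built in dimension $3m-1$.
\end{enumerate}
In particular, both statements hold for $\lambda(\Gamma^{(2m+1)})$.
\end{theorem}

\section{Light-ray configurations}

Let $T$ be a quartic tree with $m\ge0$ internal vertices, a single edge if $m=0$. Put $n=2m+2$ and $N=3m$. We write a covector on $V$ as $\zeta=(v_i,\xi_i)_{i\in[n]}$ with $\xi_i\cdot v_i=0$. The principal symbol of $L_I$ is
$$\mu_I=\sum_{i\in I}v_i\wedge\xi_i,$$
and we abbreviate $\mu_{I_e}$ to $\mu_e$.

\begin{definition}
A \emph{configuration} on $T$ consists of points $x_a\in Q$ for the vertices, and non-zero vectors $k_e=-k_{\bar e}$ and numbers $\ell_e=\ell_{\bar e}$ for the edges, such that:
\begin{enumerate}
\item[(i)] if $e=(a,b)$ then $k_e^2=k_e\cdot x_a=0$ and $x_b=x_a+\ell_ek_e$;
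\item[(ii)] the four vectors leaving an internal vertex sum to zero, and no two are proportional.
\end{enumerate}
It is \emph{flat} if all $\ell_e$ vanish. The variety of configurations is $\Sigma_T$.
\end{definition}

The null directions in $x_a^\perp\cong\C^3$ form a conic. Four distinct points of the conic satisfy exactly one linear relation, and none of its coefficients vanishes. We can therefore build a configuration outwards from one edge, which has six parameters. At each new internal vertex we choose three new points of the conic and three numbers $\ell_e$. The equations at that vertex are transverse, because the planes $k_e^\perp$ span $x_a^\perp$. Hence $\Sigma_T$ is smooth and irreducible of dimension $3n=\dim V$. The flat configurations form an irreducible subvariety.

Non-proportional null vectors in $\C^3$ are not orthogonal. So at each internal vertex the numbers
$$s=(k_1+k_2)^2,\qquad t=(k_2+k_3)^2,\qquad u=(k_1+k_3)^2$$
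are non-zero, and their sum is zero. Any such ratio $s:t:u$ can be realised with a prescribed $k_1$. The ratios at different vertices can thus be chosen independently, even on flat configurations.

A configuration determines a covector $\zeta$, by $v_i=x_i$ and $\xi_i=k_e$ for the edge $e$ pointing to leaf $i$. By (i) and (ii),
\begin{equation}\label{mu}
\mu_e=x_a\wedge k_e=x_b\wedge k_e\quad\text{for }e=(a,b),\qquad\mu_{[n]}=0.
\end{equation}
We use the letter $\zeta$ for the configuration too. Let $\Lambda_T\subset T^*V$ be the closure of the set of these covectors.

For any two edges $e,e'$ leaving an internal vertex $a$, the linear equations $x\wedge\mu_e=x\wedge\mu_{e'}=0$ have solution space $\C x_a$. Choose three of their components that are independent at $\zeta$. Near $\zeta$ in $T^*V$ they define a holomorphic solution $\hat x_a$ with $\hat x_a^2=1$, which equals $x_a$ on $\Sigma_T$. For leaves put $\hat x_i=v_i$.

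\begin{lemma}\label{ideal}
The germ of $\Sigma_T$ at any configuration embeds in $T^*V$. Its ideal is generated by the components of $\mu_{[n]}$, the functions $\mu_e^2$, and the components of $\hat x_a\wedge\mu_e$ for $a$ internal and $e$ leaving $a$.
\end{lemma}

\begin{proof}
These functions vanish on $\Sigma_T$. Work in the local ring modulo them. There $\mu_{\bar e}=-\mu_e$, and $\hat x_a\wedge\mu_e=\hat x_b\wedge\mu_e=0$ for every edge $e=(a,b)$. Let $k_e$ be the contraction of $\mu_e$ with $\hat x_a$. Then $\mu_e=\hat x_a\wedge k_e$, $k_e\cdot\hat x_a=0$ and $k_e^2=\mu_e^2=0$. The equation at $b$ gives $\hat x_b=c\,\hat x_a+\ell_ek_e$. Here $c^2=1$ and $c(\zeta)=1$, so $c=1$. It follows that $k_{\bar e}=-k_e$. Finally $\mu_{[n]}=0$ gives the sum condition in (ii). We have constructed an inverse to the map from the germ of $\Sigma_T$ to the analytic space defined by the listed functions.
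\end{proof}

\begin{lemma}\label{general}
A general configuration has the following properties.
\begin{enumerate}
\item[(i)] $v_j\wedge\mu_I\ne0$ whenever $I\neq\emptyset$, $j\notin I$ and $I\cup\{j\}\ne[n]$.
\item[(ii)] $\mu_I\wedge\mu_I\ne0$ whenever $I$ crosses some $I_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By irreducibility it suffices to find one configuration for each inequality. Let $k=k_e$, and let $z$ be a unit vector orthogonal to $k$. The rotation
$$g_{z,r}(w)=w+r\bigl((z\cdot w)k-(k\cdot w)z\bigr)-\tfrac12r^2(k\cdot w)k$$
fixes $k$ and preserves the line through the endpoints of $e$ in direction $k$. Applying it to everything beyond $e$ gives a new configuration. If the configuration is flat, with all points equal to $x$, and $z\perp x$, then it stays flat.

Write $\xi_J=\sum_{i\in J}\xi_i$. We claim that a general flat configuration satisfies
\begin{equation}\label{dot}
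k_e\cdot\xi_J\ne0\qquad\text{for }\emptyset\ne J\subsetneq I_e.
\end{equation}
Use induction on $|I_e|$, and let $e_1,e_2,e_3$ be the edges that follow $e$. If $J$ is a union of one or two of the $I_{e_j}$, then $k_e\cdot\xi_J=\pm k_e\cdot k_{e_j}\ne0$ for some $j$. Otherwise we may assume that $J_1=J\cap I_{e_1}$ is a non-empty proper subset of $I_{e_1}$. Rotate beyond $e_1$, with $z\perp x$. Then $k_e\cdot\xi_J$ becomes a polynomial in $r$ whose coefficient of $r^2$ is $-\frac12(k_{e_1}\cdot\xi_{J_1})(k_{e_1}\cdot k_e)\ne0$. This proves \eqref{dot}.

For (i), take a flat configuration with $\xi_j\cdot\xi_I\ne0$, and move $v_j$ to $x+\xi_j$. Then $v_j\wedge\mu_I=\xi_j\wedge x\wedge\xi_I\ne0$.

For (ii), put $k=k_e$, $w=\xi_{I\cap I_e}$ and $w'=\xi_{I\setminus I_e}$. By \eqref{dot} for $e$ and $\bar e$ we may assume that $k\cdot w$ and $k\cdot w'$ are non-zero. Rotating beyond $e$ with $z\perp x$ changes $\det(k,w,w')$ by $-r(k\cdot w)\det(k,z,w')$. This is non-zero for $r\neq0$, since $k$ and $z$ span the orthogonal complement of $k$ in $x^\perp$. So we may assume that $k,w,w'$ are independent. Now apply $g=g_{x,1}$ beyond $e$. We get $\mu_I=x\wedge w'+(x+k)\wedge g(w)$, and hence $\mu_I\wedge\mu_I=2\,x\wedge w'\wedge k\wedge w\ne0$.
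\end{proof}

On $Q^m\times V$ we have $q_e=1-(x_a\cdot x_b)^2$. Number the edges $0,\ldots,N$.

\begin{lemma}\label{node}
The variety $\Lambda_T$ is the conormal variety of an irreducible hypersurface $\Delta_T\subset V$. Near a configuration with all $\ell_e\ne0$, the functions $q_1,\ldots,q_N$ and $v$ are coordinates on $Q^m\times V$, and
$$q_0=\rho(v)-\sum_{j=1}^N\alpha_jq_j,$$
where the $\alpha_j$ are units and $\rho=0$ is a reduced equation of a smooth branch of $\Delta_T$.
\end{lemma}

\begin{proof}
At the configuration, $dq_e=2\ell_e\,k_e\cdot(dx_b-dx_a)$. A combination $\sum c_e\,dq_e$ has no component along the internal variables exactly when $c_e\ell_e$ is the same for the four edges at each internal vertex, and hence for all edges. So there is one such combination up to scale, namely
\begin{equation}\label{landau}
\sum_e\frac{dq_e}{2\ell_e}=\sum_i\xi_i\cdot dv_i .
\end{equation}
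This gives the coordinates and the formula for $q_0$, with $\alpha_j=\ell_0/\ell_j$ and $d\rho=2\ell_0\zeta$ at the given point. Nearby configurations have all $q_e=0$ and satisfy \eqref{landau}, so they lie in the conormal bundle of $\rho=0$. Both spaces have dimension $3n$, so their germs agree.
\end{proof}

\begin{example}
For $m=1$ the four vectors $v_i-x=\ell_i\xi_i$ lie in $x^\perp$. So $\det(v_i\cdot v_j-1)$ vanishes on $\Delta_T$.
\end{example}

\section{A brief interlude on microdifferential operators}

We collect here the facts about $\D$-modules that we need; see \cite{Ka1,Ka2}. Fix a non-zero covector $\zeta$. Let $\E$ be the ring of germs at $\zeta$ of microdifferential operators, and let $\E(j)$ consist of those of order at most $j$. Let $\cO_\zeta$ be the local ring of germs at $\zeta$ that are homogeneous of degree zero. We regard a homogeneous germ of any degree as an element of $\cO_\zeta$, by dividing by a power of a fixed linear function that does not vanish at $\zeta$.

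\begin{enumerate}
\item[(E1)] The ring $\E$ is flat over $\D$, and the principal symbol identifies $\E(j)/\E(j-1)$ with $\cO_\zeta$. An operator, or a square matrix of operators, is invertible if its symbol is invertible at $\zeta$. The ring $\E(0)$ is local, so Nakayama's lemma applies to it.

\item[(E2)] For a $\D$-module $\M$ put $\M_\zeta=\E\otimes_\D\M$. For $u\in\M$ put $\gr u=\E(0)u/\E(-1)u$. This is the quotient of $\cO_\zeta$ by the symbols of the operators in $\D$ that annihilate $u$. These symbols define the characteristic variety $\Ch(\D u)$. We have $u=0$ in $\M_\zeta$ if and only if $\zeta\notin\Ch(\D u)$.

\item[(E3)] Every component of a characteristic variety has dimension at least $\dim V$. Let $\Sigma$ be a smooth conic germ of that dimension at $\zeta$, and suppose that its ideal annihilates $\gr u$. Then either $u=0$ in $\M_\zeta$, or $\gr u=\cO_{\Sigma,\zeta}$. In the second case we say that $u$ is \emph{simple along $\Sigma$ at $\zeta$}. Then $\Sigma$ has multiplicity one in $\Ch(\D u)$.

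\item[(E4)] Holonomic modules have finite length, and multiplicities add in exact sequences. Let $\gamma$ be the monodromy of the solutions of a holonomic module around a general point of an irreducible hypersurface. By Kashiwara's index theorem, $\rank(\gamma-1)$ is at most the multiplicity of the conormal variety of that hypersurface.
\end{enumerate}

Holonomicity is preserved by external products and direct images \cite{Be,Ka1}. The distributions $G(1,g)$ and $\phi(1,g)$ on $SU(2)$ are holonomic. Indeed, with $g_0=\cos\theta$, they are killed by $(1-g_0^2)(1-L^2)$ and by the conjugation vector fields. The symbols of these operators cut out the zero section, the conormals of $g_0=\pm1$, and the fibres over $\pm1$. It follows that every integral over a tree of a polynomial times derivatives of these kernels is holonomic. In particular $\lambda(W_n)$ is holonomic.

\section{The scalar web of a quartic tree}

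We treat real integrals and cohomology classes together.

\begin{definition}
An \emph{integration} on a tree $\tau$ is a $\D$-linear map $\int:\mathcal K\to\M$. Here $\mathcal K$ is a module over the algebraic differential operators in all the vertex variables, and the map must kill $L_a\mathcal K$ for each internal vertex $a$.

For $e=(a,b)$, let $\bL_e$ be the sum of the $L_c$ over all vertices $c$ on the side of $b$. An element $\Phi\in\mathcal K$ is \emph{admissible} if $\sum_cL_c\Phi=0$, where $c$ runs over all vertices, and $x_a\wedge\bL_e\Phi=x_b\wedge\bL_e\Phi=0$ for every $e=(a,b)$.
\end{definition}

\begin{example}
Real integration is the case in which $\mathcal K$ consists of distributions and $\int$ integrates out the internal variables. For de Rham integration on $T$, let $\mathcal K$ consist of the polynomial multiples of the products $\Phi_{\mathbf j}=\prod_eq_e^{-j_e-1/2}$. Let $\int\Psi$ be the class of $\Psi\prod_a\Omega_a$ in the top de Rham cohomology, over $K$, of the double cover of $Q^m\setminus\{\prod q_e=0\}$. We may also take direct sums of integrations, and replace $\M$ by a quotient.

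In both cases a product of invariant kernels $\kappa_e(x_a,x_b)$ is admissible. Indeed $\bL_e$ acts on it by replacing $\kappa_e$ with $L_b\kappa_e=-L_a\kappa_e$, and $x_c\wedge L_c=0$ for every $c$.
\end{example}

For a polynomial $p$ in the internal variables and any $\Psi\in\mathcal K$ we have
\begin{equation}\label{ibp}
\int p\,\bL_e\Psi=L_{I_e}\int p\,\Psi-\int(\bL_ep)\,\Psi .
\end{equation}
Let $\cP_{\mathbf d}$ be the space of polynomials that are homogeneous of degree $d_a$ in each internal variable $x_a$. It is finite-dimensional and stable under $\bL_e$. Below, a polynomial $p$ may also have coefficients in $\cO(V)$; these simply move outside the integral.

\begin{lemma}\label{numerators}
Let $\Phi$ be admissible on $\tau$, let $u=\int\Phi$, and let $\zeta$ be a non-zero covector.
\begin{enumerate}
\item[(i)] Suppose that for some internal vertex $a$, no $x\ne0$ satisfies $x\wedge\mu_e=0$ at $\zeta$ for all $e$ leaving $a$. Then $\int p\,\Phi=0$ in $\M_\zeta$ for every $p$.
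\item[(ii)] Suppose that $\tau=T$ and $\zeta\in\Sigma_T$. If $p$ is even in each internal variable, then $\int p\,\Phi=B_pu$ in $\M_\zeta$, where $B_p\in\E(0)$ has symbol $p(\hat x)$. Moreover, $\hat x_a\wedge\mu_e$ annihilates $\gr u$ for all $a$ and all $e$ leaving $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $x_a^2=1$, we may assume that $p\in\cP_{\mathbf d}$ with all $d_a>0$, and in (ii) with all $d_a$ even. Let $\mathcal L$ be the $\E(0)$-module generated by the $\int p\,\Phi$ with $p\in\cP_{\mathbf d}$. There is a surjection
$$\cO_\zeta\otimes\cP_{\mathbf d}\longrightarrow\mathcal L/\E(-1)\mathcal L .$$
Take $p'$ of degree one less in $x_a$, and apply \eqref{ibp} to $\int p'\,(x_a\wedge\bL_e)\Phi=0$. The last term of \eqref{ibp} lies in $\mathcal L$ and has lower order than the first. So the components of $p'\,(x_a\wedge\mu_e)$ lie in the kernel of the surjection.

In case (i), the components of the $x_a\wedge\mu_e$ span all linear forms in $x_a$ over $\cO_\zeta$. So the kernel is everything, and $\mathcal L=0$ by Nakayama's lemma.

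In case (ii), the kernel contains all multiples of the three linear forms that define $\hat x_a$, for each $a$. So the surjection factors through the evaluation $p\mapsto p(\hat x)\in\cO_\zeta$. The polynomial $\prod_a(x_a^2)^{d_a/2}$ evaluates to $1$ and has integral $u$. By Nakayama's lemma $\mathcal L=\E(0)u$, and the class of $\int p\,\Phi$ in $\gr u$ is $p(\hat x)$. Choosing $p'$ with $p'(\hat x)$ a unit gives the last assertion.
\end{proof}

The \emph{scalar web} of $T$ is the real integral
$$Y_T=\int\Phi_T,\qquad\Phi_T=\prod_e\phi(x_a,x_b).$$
Its de Rham counterpart is $\int\Phi_{\mathbf 0}=[\omega]$. For an edge $e=(a,b)$ put $\pi_e=(x_a\cdot x_b)\,x_a\wedge x_b$. This is even in each variable, and its value on a configuration is $\ell_e\,x_a\wedge k_e$.

\begin{lemma}\label{simple}
Let $\Phi$ be admissible on $T$, and let $\zeta\in\Sigma_T$. Suppose that for every edge $e$,
\begin{equation}\label{collapse}
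\int(1-\bL_e^2)\Phi=0\quad\text{in }\M_\zeta.
\end{equation}
Then $\int\Phi$ is zero in $\M_\zeta$ or simple along $\Sigma_T$ at $\zeta$. Condition \eqref{collapse} always holds for $\Phi_{\mathbf 0}$, and it holds for $\Phi_T$ if $\ell_e\ne0$.
\end{lemma}

\begin{proof}
Put $u=\int\Phi$. Then $L_{[n]}u=0$, and \eqref{collapse} says that $(1-L_{I_e}^2)u=0$. Together with Lemmas~\ref{ideal} and~\ref{numerators}(ii), this shows that the ideal of $\Sigma_T$ annihilates $\gr u$. Now apply (E3).

As an algebraic function, $q_e^{-1/2}=1/\sin\theta$ is killed by $1-L_b^2$. This settles the case of $\Phi_{\mathbf0}$. By \eqref{green}, $\Phi'=(1-\bL_e^2)\Phi_T$ is obtained from $\Phi_T$ by putting the invariant kernel $4\pi\bigl(\delta(x_a,x_b)+\delta(x_a,-x_b)\bigr)$ on $e$. So $\Phi'$ is admissible and $\pi_e\Phi'=0$. If $\ell_e\ne0$, some component of $\pi_e$ is non-zero at $\zeta$. Lemma~\ref{numerators}(ii) then gives an invertible operator that kills $\int\Phi'$.
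\end{proof}

We must now exclude the first alternative in Lemma~\ref{simple}. In other words, we must show that the real integral does detect $\Delta_T$.

\begin{theorem}\label{nonzero}
The scalar web $Y_T$ is simple along $\Sigma_T$ at every configuration with all $\ell_e\ne0$.
\end{theorem}

\begin{proof}
By Lemma~\ref{simple} it is enough to prove that $\Lambda_T\subseteq\Ch(\D Y_T)$. We use induction on $m$. For $m=0$, the function $Y_T=q^{-1/2}$ changes sign around $\Delta_T$, and (E4) applies. In the variable $g=v_1^{-1}v_2$, this case says that $\phi(1,g)$ is simple along the conormal of $g_0=1$, away from $g=1$.

Let $m\ge1$. Some internal vertex is adjacent to three leaves, say $1,2,3$. Deleting these leaves gives a quartic tree $T'$. By \eqref{green},
$$f:=(1-L_1^2)Y_T=8\pi\,\phi(v_1,v_2)\,\phi(v_1,v_3)\,Y_{T'}(v_1,v_4,\ldots,v_n).$$
Choose $\zeta\in\Sigma_T$ with $\ell_e=0$ on the edge to leaf $1$, and $\ell_e\ne0$ on all other edges. It restricts to a configuration $\zeta'$ on $T'$, whose covector at $v_1$ is $\xi'=\xi_1+\xi_2+\xi_3$. As covectors on $V$,
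$$\zeta=\zeta'+\xi_2\cdot(dv_2-dv_1)+\xi_3\cdot(dv_3-dv_1).$$
The last two terms are conormal to $v_1\cdot v_2=1$ and to $v_1\cdot v_3=1$.

Use $v_1^{-1}v_2$ and $v_1^{-1}v_3$ as coordinates in place of $v_2$ and $v_3$. Then $f$ is an external product of three distributions. By induction, each is simple at the corresponding component of $\zeta$. So $f$ is simple at $\zeta$ along the product $\Sigma'$ of the three germs. Within $\Sigma'$ we may scale the last two terms above by independent factors $r_2,r_3$. The symbol $\xi_1^2$ of $L_1^2$ then becomes $(\xi'-r_2\xi_2-r_3\xi_3)^2$, which contains the non-zero term $2r_2r_3\,\xi_2\cdot\xi_3$. Also $\xi_1^2$ vanishes at $\zeta$. Hence $\xi_1^2$ is neither zero nor a unit in the integral domain $\cO_{\Sigma',\zeta}$.

We claim that $Y_T\notin\E f$. Suppose otherwise. We have $Y_T\notin\E(-3)f$, because $f\notin\E(-1)f$. So there is a least $j\geq-2$ with $Y_T\in\E(j)f$. Let $b\ne0$ be the class of $Y_T$ in $\E(j)f/\E(j-1)f\cong\cO_{\Sigma',\zeta}$. The class of $f=(1-L_1^2)Y_T$ in degree $j+2$ is $-\xi_1^2b\ne0$. This forces $j=-2$ and $-\xi_1^2b=1$, a contradiction.

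Thus the image of $Y_T$ in $(\M/\D f)_\zeta$ is not zero. In this quotient, \eqref{collapse} holds for every edge. By Lemma~\ref{simple} the image is simple along $\Sigma_T$ at $\zeta$. So its characteristic variety contains the irreducible variety $\Lambda_T$, and therefore so does $\Ch(\D Y_T)$.
\end{proof}

\section{The sum of all connected webs}

Write $W=\lambda(W_n)$, and let
$$\Wodd(v)=2^{-n}\sum_{\epsilon\in\{\pm1\}^n}\epsilon_1\cdots\epsilon_n\,W(\epsilon_1v_1,\ldots,\epsilon_nv_n).$$
By \eqref{green}, $\Wodd$ is obtained from Definition~\ref{rules} by replacing $G$ with $\phi/8\pi$ on each edge that ends at a leaf. In physical terms, each ray is extended to a full line.

\begin{theorem}\label{nocancel}
Suppose that $\lambda(\col(\tau))\ne0$ for some cubic tree $\tau$ that refines $T$. At a general $\zeta\in\Sigma_T$ we have $\Wodd=B\,Y_T$, where $B\in\E(0)$ is invertible.
\end{theorem}

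\begin{proof}
For any tree $\tau$, let $\Psi_\tau$ be the product with $\phi$ on the leaf edges and $G$ on the internal edges. Suppose that $\tau$ occurs in Definition~\ref{rules} and has $r$ vertices of degree three. Its integrand is a sum of terms
$$p\;\bL_{e_r}\cdots\bL_{e_1}\Psi_\tau ,$$
where we suppress the components of the $\bL_e$. The polynomial $p$ is linear in the variable of each vertex of degree three, and does not involve the vertices of degree four. To see this, orient the edges away from leaf $1$, use $L_a\kappa_e=-L_b\kappa_e$ to move each derivative to the head of its edge, and apply first the derivatives nearest to leaf $1$. Each $\bL_e$ then acts only on the kernel of $e$.

By \eqref{ibp}, the integral of such a term is $L_{I_{e_r}}\cdots L_{I_{e_1}}\int p\,\Psi_\tau$, plus operators of order less than $r$ applied to integrals $\int p'\,\Psi_\tau$. Each $p'$ has the same degrees as $p$.

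\smallskip
\emph{Trees that do not refine $T$.} We show that Lemma~\ref{numerators}(i) applies, so that these contribute zero at $\zeta$. If some branch $I$ of $\tau$ crosses a branch of $T$, then $\mu_I\wedge\mu_I\ne0$ by Lemma~\ref{general}. In that case $x\wedge\mu_I=0$ has no non-zero solution.

Otherwise $\tau$ and $T$ have a common refinement $\tau'$. Some internal edge $e=(a,b)$ of $T$, viewed in $\tau'$, is contracted to a vertex $w$ of $\tau$. Suppose that $x\wedge\mu_I=0$ for all branches $I$ at $w$. The same then holds for the branches of $\tau'$ at either end of $e$, since these are unions of branches at $w$. At the end lying over $a$, they include $I_e$ and at least one other branch of $T$ at $a$. Hence $x\in\C x_a$. Similarly $x\in\C x_b$, and $x=0$ because $\ell_e\ne0$.

\smallskip
\emph{Trees that refine $T$.} Each internal vertex $a$ of $T$ is either a vertex of degree four in $\tau$, or has been replaced by two vertices of degree three joined by a new edge $h$. In the second case $\mu_h=x_a\wedge k_h$, where $k_h$ is the sum of two of the vectors leaving $a$. So $\mu_h^2=k_h^2\ne0$.

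Let $p$ run through a basis of $\cP_{\mathbf d}$, and write $p|_h$ for the result of identifying the variables at the two ends of $h$. By \eqref{green} and \eqref{ibp},
$$\int p|_h\,\Psi_{\tau/h}=\int p\,(1-\bL_h^2)\Psi_\tau=-L_{I_h}^2\int p\,\Psi_\tau+\sum_{p'}A_{pp'}\int p'\,\Psi_\tau ,$$
where the $A_{pp'}$ have order at most one. This square system has scalar symbol $-\mu_h^2$, so it can be inverted by (E1). We contract the $r/2$ new edges in this way, one at a time. The resulting polynomials have degree $0$ or $2$ in each internal variable of $T$. By Lemma~\ref{numerators}(ii), their integrals are order-zero operators applied to $\int\Psi_T$. Finally $\int\Psi_T=(8\pi)^{1-m}Y_T$. Indeed, integrating from the leaves inwards, each $G$ is integrated against an even function and may be replaced by its even part.

\smallskip
\emph{The symbol.} The orders add up to $r-2(r/2)=0$, so $\Wodd=BY_T$ with $B\in\E(0)$. Up to a non-zero constant, the symbol of $B$ on $\Sigma_T$ is the sum over the refinements of $T$ of the rules in Definition~\ref{rules}, with the following substitutions. The kernel on an edge of $T$ becomes $1$. The kernel on a new edge $h$ becomes $-1/k_h^2$. A gradient acting on an outgoing edge $e$ becomes $-k_e$, by \eqref{mu}. This is a regular function on $\Sigma_T$, and we must show that it is not zero.

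Evaluate it on flat configurations. All leaves carry the same vector $x$, and all $k_e$ are orthogonal to $x$. Consider a vertex of $T$ at which the edges $1,2,3$ carry $x$. The vertex of degree four gives zero. In the refinement $12|34$, the first vertex of degree three gives $-(k_1-k_2)$. At the second, only the term $\delta^{\alpha_3\alpha_4}(\nabla_3-\nabla_4)$ survives. The result on edge $4$ is
$$-f^{c_1c_2c}f^{c_3c_4c}\,\frac{(k_1-k_2)\cdot(k_3-k_4)}{(k_1+k_2)^2}\;x=f^{c_1c_2c}f^{c_3c_4c}\,\frac{t-u}{s}\;x .$$
The other two refinements are similar. So edge $4$ again carries a multiple of $x$, and we may continue through the tree. The symbol is a non-zero multiple of
$$\sum_\tau\pm\lambda(\col(\tau))\prod_aR_{a,\tau},\qquad R_{a,\tau}\in\Bigl\{\frac{t_a-u_a}{s_a},\ \frac{u_a-s_a}{t_a},\ \frac{s_a-t_a}{u_a}\Bigr\}.$$
Here $\tau$ runs over the $3^m$ cubic refinements of $T$, and its channel at $a$ selects $R_{a,\tau}$. The three functions at one vertex have different poles, and the ratios at different vertices are independent. So the $3^m$ products are linearly independent, and the sum is not zero.
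\end{proof}

\section{The Calabi--Yau variety of a quartic tree}

From now on $m\ge1$. By a \emph{Calabi--Yau variety} we mean a normal projective Gorenstein variety with canonical singularities and trivial canonical bundle, such that $H^j(\cO)=0$ for $j$ strictly between $0$ and the dimension.

\begin{lemma}\label{cy}
For general $v$, $X_v$ is a Calabi--Yau variety of dimension $N=3m$. The form $\omega$ spans the holomorphic $N$-forms on any resolution of $X_v$.
\end{lemma}

\begin{proof}
The $q_e$ define distinct irreducible divisors, and their product has degree eight in each internal variable. So $X_v$ is normal and Gorenstein, and $\omega$ trivialises its canonical bundle. The direct image of $\cO$ on $(\PP^3)^m$ is the sum of the trivial and canonical bundles, which gives the vanishing of $H^j(\cO)$. It remains to show that $\omega$ is square integrable, for then it extends to any resolution. Up to a constant, $\int|\omega|^2$ is the Fubini--Study integral of $\prod_e|q_e|^{-1}$, evaluated on representatives of Hermitian norm one.

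After a change of phase and a real rotation, such a representative is $x=(\cos\beta,i\sin\beta,0,0)$. Then
$$q(x,z)=w^2+(x\cdot x)(z_3^2+z_4^2),$$
where $w=x_1z_2-x_2z_1$ is a unitary coordinate. For $0<\varepsilon<1$, scaling gives $\int_\C|w^2+c|^{-1-\varepsilon}d^2w=C_\varepsilon|c|^{-\varepsilon}$ with $C_\varepsilon<\infty$. Writing the integral over $\PP^3$ as a Gaussian integral over $\C^4$, we obtain
$$\int_{\PP^3}|q(x,z)|^{-1-\varepsilon}\,dz\le C'_\varepsilon\,|x\cdot x|^{-\varepsilon}.$$
The right side is in $L^p$ when $\varepsilon p<2$. By H\"older's inequality, the operator with kernel $|q|^{-1}$ therefore preserves $\bigcap_{p<\infty}L^p(\PP^3)$. This space is closed under products and contains $1$.

Now integrate $\prod_e|q_e|^{-1}$ over all the variables, leaves included, working inwards. The result is finite. By Fubini's theorem $\omega$ is square integrable for almost every $v$. In a family of resolutions it thus has no horizontal poles, so it is holomorphic for general $v$.
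\end{proof}

Choose a Zariski open set $V'\subset V$ over which the $X_v$ have a smooth projective family of resolutions $\tilde X_v$. We shrink $V'$ when convenient. The complex local system $H^N(\tilde X_v)$ is a direct sum of irreducible local systems, each of which is a complex subvariation of Hodge structure \cite[Proposition 1.13]{De87}. The line $H^{N,0}=\C\omega$ lies in one of them, which we call $\bS$.

By irreducibility, $\bS$ is spanned by the parallel transports of the values of $\omega$ on any small ball. It is thus the local system of the Picard--Fuchs system of $\omega$. This description does not change on a finite \'etale cover of $V'$. So $\bS$ stays irreducible on every such cover.

\begin{lemma}\label{ramified}
The monodromy $\gamma$ around a general point of $\Delta_T$ acts non-trivially on $\bS$.
\end{lemma}

\begin{proof}
Take a curve $C\subset V$ that meets $V'$ and is transverse to $\Delta_T$ at a general point. Let $Z$ be the cover of $Q^m\times C$ defined by $y_e^2=q_e$ for all $e$. Its fibres map to the $X_v$ by $y=\prod y_e$. By Lemma~\ref{node}, $Z$ is smooth at the point given by the configuration, with coordinates $y_0,\ldots,y_N$ and
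$$\rho=y_0^2+\sum_j\alpha_jy_j^2 .$$
So $\rho$ has a non-degenerate critical point there. The form $\omega$ is a unit times $dy_1\cdots dy_N/y_0$, so $d\rho\wedge\omega$ is a volume form. If $\delta_\rho$ is the vanishing sphere, it follows that $\int_{\delta_\rho}\omega$ is asymptotic to a non-zero multiple of $\rho^{(N-1)/2}$.

Let $\tilde Z$ be a smooth projective model of the component of $Z$ through this point, unchanged near the point and mapping to a completion of $C$. For small $\rho\neq0$, the rational map from $\tilde Z_\rho$ to $\tilde X_\rho$ induces a morphism of local systems $H^N(\tilde X_\rho)\to H^N(\tilde Z_\rho)$ that sends $\omega$ to $\omega$. If $\gamma$ fixed $\bS$, then $\omega$ would be a $\gamma$-invariant class on $\tilde Z_\rho$.

By the local invariant cycle theorem \cite[6.2.9]{BBD}, every invariant class extends to the part of $\tilde Z$ over a small disc. The sphere $\delta_\rho$ bounds a ball there. This would give $\int_{\delta_\rho}\omega=0$, a contradiction.
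\end{proof}

\begin{theorem}\label{group}
The Hodge numbers $h^{p,N-p}$ of $\bS$ are non-zero for all $0\le p\le N$, and the cup product is non-degenerate on $\bS$. The Lie algebra $\mathfrak s$ of the Zariski closure of the monodromy group is $\mathfrak{sp}(\bS)$ for odd $m$ and $\mathfrak{so}(\bS)$ for even $m$. In both cases it is simple.
\end{theorem}

\begin{proof}
Let $X^\circ_v\subset X_v$ be the affine open set where $y\ne0$ and all $x_a^2\ne0$. Let $\mathcal H$ be the part of its de Rham cohomology $H^N$, over $K$, that is odd under $y\mapsto-y$. It is spanned by the classes $\int p\,\Phi_{\mathbf j}$ with $p$ even in each internal variable.

Work at a general $\zeta\in\Sigma_T$. The element $\bL_e\Phi_{\mathbf j}$ is a non-zero multiple of $\pi_e\Phi_{\mathbf j'}$, where $\mathbf j'$ is obtained from $\mathbf j$ by raising $j_e$ by one. By Lemma~\ref{numerators}(ii), $\int\Phi_{\mathbf j'}\in\E\int\Phi_{\mathbf j}$. Hence all the spanning classes lie in $\E[\omega]$. Finitely many of them span $\mathcal H$ over $K$. By Lemma~\ref{simple}, these generate a holonomic module in which $\Lambda_T$ has multiplicity at most one. So by (E4),
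\begin{equation}\label{rankone}
\rank(\gamma-1)\le1\quad\text{on the odd part of }H^N(X_v^\circ).
\end{equation}

The kernel of $H^N(\tilde X_v)\to H^N(X_v^\circ)$ is a subvariation with no part of type $(N,0)$ or $(0,N)$ \cite[8.2.8]{De23}. Every non-zero subvariation of $\bS+\bar\bS$ maps onto $\bS$ or $\bar\bS$, and so has such a part. Therefore $\bS+\bar\bS$ injects, and its image lies in the odd part. By Lemma~\ref{ramified}, $\gamma$ is non-trivial on both $\bS$ and $\bar\bS$. Now \eqref{rankone} forces $\bS=\bar\bS$, and $\gamma-1$ has rank one on $\bS$.

The cup product pairs $\omega$ with $\bar\omega$ non-trivially, so it is non-degenerate on the irreducible system $\bS$. Suppose that $h^{p,N-p}=0$ for some $0<p<N$. By Griffiths transversality, the step $F^{p+1}=F^p$ of the Hodge filtration would be a proper non-zero flat subbundle. This is impossible.

The algebra $\mathfrak s$ is semisimple \cite[4.2.9]{De23}. It acts irreducibly, and it is normalised by the pseudo-reflection $\gamma$. By \cite[Theorem 1.4]{Katz}, a Lie algebra with these three properties is $\mathfrak{sl}$, $\mathfrak{sp}$ or $\mathfrak{so}$ of the given space. Ours preserves a $(-1)^N$-symmetric form, which decides the case. Since $\dim\bS\ge N+1$, it is simple.
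\end{proof}

Recall that $\cS_T$ is the simple holonomic module that extends the Picard--Fuchs system of $\omega$. It is the only composition factor of $\D[\omega]$ that has full support.

\begin{theorem}\label{factor}
The module $\D Y_T$ has exactly one composition factor whose characteristic variety contains $\Lambda_T$, and this factor is $\cS_T$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{simple} to the direct sum of real and de Rham integration, with $\Phi=(\Phi_T,\Phi_{\mathbf0})$. It shows that $\Lambda_T$ has multiplicity at most one in the module generated by the pair $(Y_T,[\omega])$. So that module has at most one composition factor of the stated kind. It maps onto $\D[\omega]$, and $\Lambda_T\subseteq\Ch(\cS_T)$ by Lemma~\ref{ramified} and (E4). So the factor exists and is $\cS_T$. The module also maps onto $\D Y_T$, which has such a factor by Theorem~\ref{nonzero}.
\end{proof}

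\section{The functions needed for the soft anomalous dimension}

Two more lemmas are needed before we prove the main theorem.

\begin{lemma}\label{analytic}
The distribution $W$ is real analytic on $V_E$.
\end{lemma}

\begin{proof}
By \eqref{ibp}, as in Section~6, it is enough to treat the integral over a tree of a polynomial times a product of kernels $G$. We use induction on the number of internal vertices. A single edge is analytic off the diagonal. Otherwise, applying $1-L_i^2$ sets the variable of the vertex next to leaf $i$ equal to $v_i$. This gives a sum of products of integrals over smaller trees, which is analytic on $V_E$. The operator $\sum_i(1-L_i^2)$ is elliptic with analytic coefficients, so the result follows by elliptic regularity.
\end{proof}

\begin{lemma}\label{level}
If $d<N$ and $K_1$ is as in Definition~\ref{built}, then the differential Galois group of the Picard--Fuchs system of $\omega$ over $K_1$ has Lie algebra $\mathfrak s$.
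\end{lemma}

\begin{proof}
Let $\bH$ be the total cohomology of the family that defines $K_1$. Gauss--Manin systems have regular singularities, so their Galois groups over $K$ are the Zariski closures of their monodromy groups. The monodromy Lie algebra of $\bH\oplus\bS$ is semisimple. It is therefore $\mathfrak s\oplus\mathfrak s'$, where $\mathfrak s'$ acts trivially on $\bS$. We must show that $\mathfrak s$ acts trivially on $\bH$.

At a very general base point, let $P$ be the operator on $\bH\oplus\bS$ that multiplies classes of type $(p,q)$ by $p$. It normalises the monodromy algebra, because the connected monodromy group is normal in the Mumford--Tate group \cite[Theorem 1]{An}. Hence $P=h+P'$, where $h\in\mathfrak s$ and $P'$ commutes with $\mathfrak s$. By Schur's lemma and Theorem~\ref{group}, the eigenvalues of $h$ on $\bS$ are $N/2,N/2-1,\ldots,-N/2$, and all of them occur.

Write $h=(h_1\ge h_2\ge\cdots\ge0)$ in the standard coordinates of a Cartan subalgebra. In type $D$ the last coordinate is zero, so in all cases $h$ is conjugate to $-h$. On the irreducible representation with highest weight $\nu\ne0$, the largest and smallest eigenvalues of $h$ thus differ by $2\sum_j\nu_jh_j$, a sum of non-negative terms. If $\nu_1\ge1$, this is at least $2h_1=N$. Otherwise the representation is a spin representation. Then $N$ is even, so $N\ge6$, and the difference is
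$$\sum_jh_j\ge\frac N2+\Bigl(\frac N2-1\Bigr)+\Bigl(\frac N2-2\Bigr)\ge N .$$

If $\mathfrak s$ acted non-trivially on $\bH$, there would be a non-trivial irreducible $\mathfrak s$-submodule on which $P'$ is a scalar. Two eigenvalues of $P$ on $\bH$ would then differ by at least $N$. But they all lie in $[0,d]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) By the Jacobi identity, each $\col(\tau)$ is a linear combination of colour factors of cubic trees whose internal vertices form a path \cite{DDM}. So $\lambda$ is non-zero on one of these. Contracting the first, third, \ldots, $(2m-1)$th edges of its path gives a quartic tree $T$. Fix a general $\zeta\in\Sigma_T$.

By Theorem~\ref{nocancel}, the holonomic modules $\D\Wodd$ and $\D Y_T$ and their sum all agree at $\zeta$. So by Theorem~\ref{factor}, $\cS_T$ is a composition factor of $\D\Wodd$. It is therefore a factor of $\D W(\epsilon_1v_1,\ldots,\epsilon_nv_n)$ for some choice of signs. The family $X_v$ and the form $\omega$ do not change under $v_i\mapsto-v_i$. Hence $\cS_T$ is a factor of $\D W$.

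Next restrict to $O$. By Lemma~\ref{analytic}, an element of $\D W$ that vanishes on $O$ is supported where two of the $v_i$ coincide. It is then killed by a power of $\prod_{i<j}(1-v_i\cdot v_j)$. So the kernel of restriction is a torsion module, and $\cS_T$ is a factor of $\D(W|_O)$.

By Lemma~\ref{general}(i), each split term is killed by an operator whose symbol is non-zero at $\zeta$. So $F-W|_O$ vanishes at $\zeta$. By (E2) it is killed by some $A\in\D$ whose symbol is non-zero at $\zeta$. Thus $AF=AW|_O$ is holonomic. The quotient $\D(W|_O)/\D AF$ is a quotient of $\D/\D A$, so its characteristic variety does not contain $\zeta$. Since $\zeta\in\Ch(\cS_T)$, the factor $\cS_T$ occurs in $\D AF$.

(ii) Suppose that $F$ is built in dimension $d<N$. Shrinking $O$, we may assume that $F\in K_r$, and then $f=AF\in K_r$. We use the Galois theory of linear partial differential systems \cite[Appendix D]{PS}. Let $E$ be the Picard--Vessiot field of the finite-rank system $K\otimes\D f$, and let $\bG$ be its group. The $\bG$-orbit of $f$ spans the solution space. Indeed, a proper invariant subspace containing $f$ would give a further differential equation for $f$.

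Let $\bG_i\subseteq\bG$ be the Galois group over $K_i$. The extension $K_1/K$ is Picard--Vessiot, so $\bG_1$ is normal in $\bG$. For $i\ge1$, either $\bG_{i+1}$ has finite index in $\bG_i$, or it is normal with abelian quotient. Let $\mathbf P$ be the last term of the derived series of the identity component of $\bG_1$. It is connected and perfect, so it lies in every $\bG_i$, and it therefore fixes $f$. It is also normal in $\bG$, so it fixes the whole orbit of $f$. Hence $\mathbf P$ is trivial, and the identity component of $\bG_1$ is solvable.

But by (i) and Lemma~\ref{level}, $\bG_1$ has a quotient with the simple Lie algebra $\mathfrak s$. This is a contradiction. The final assertion of the theorem follows from Lemma~\ref{split}.
\end{proof}

The annihilator of $AF$ does not change under analytic continuation. So (ii) also holds for the continuation of $F$ to Minkowski kinematics.

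The hypothesis on $\lambda$ is mild. For a simple gauge group and non-trivial representations, the colour factors of path-shaped trees are non-zero operators, because a simple Lie algebra is not nilpotent. We finish by checking that colour conservation does not remove the threefold in the simplest physical case.

\begin{corollary}
Consider two massive quarks and two massive antiquarks forming a colour singlet of $SU(N_c)$, with $N_c\ge2$ and general directions. Some matrix element of $\Gamma^{(3)}$ between singlet states involves the Picard--Fuchs system of \eqref{octic}, in the sense of Theorem~\ref{main}(i). It is not built in dimension $2$.
\end{corollary}

\begin{proof}
Let lines $1$ and $2$ be the quarks. Up to sign, the colour factor of the tree $12|34$ is
$$[\bT_1\cdot\bT_2,[\bT_3\cdot\bT_4,\bT_2\cdot\bT_3]].$$
On singlets, $\bT_3\cdot\bT_4=\bT_1\cdot\bT_2$. This operator is Hermitian, so the double commutator vanishes only if $\bT_1\cdot\bT_2$ commutes with $\bT_2\cdot\bT_3$. The singlet space has dimension two. The state that pairs $2$ with $3$ and $1$ with $4$ spans an eigenspace of $\bT_2\cdot\bT_3$. It is not an eigenvector of $\bT_1\cdot\bT_2$, which is a combination of the identity and the exchange of $1$ and $2$. So some matrix element of the colour factor is non-zero, and Theorem~\ref{main} applies.
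\end{proof}

\section{Further comments and open problems}

Theorem~\ref{main} is a lower bound on the functions that $\Gamma$ requires; it does not evaluate $\Gamma$. The following questions remain.

\begin{enumerate}
\item[(1)] What happens at even loop orders? A quartic tree has an even number of leaves, so our argument does not apply to them.
\item[(2)] At three loops, one massive line gives polylogarithms \cite{GZ} and four do not. Where is the threshold? The cases of two and three massive lines require a study of how the system of \eqref{octic} degenerates as directions become lightlike.
\item[(3)] What are the Hodge numbers of $\bS$? We have shown only that they are all non-zero. Do the varieties $X_v$ have crepant resolutions?
\item[(4)] Is $\Gamma^{(3)}$ built in dimension three? If so, which further varieties occur, and can the constraints of \cite{GLM,HM} determine it within iterated integrals of their periods?
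\item[(5)] Our results concern general directions. On which special loci, such as symmetric configurations of four heavy quarks, does the Picard--Fuchs system reduce to one of elliptic or polylogarithmic type?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ADG} \O. Almelid, C. Duhr and E. Gardi, Three-loop corrections to the soft anomalous dimension in multileg scattering, \emph{Phys. Rev. Lett.} 117 (2016), 172002.

\bibitem{An} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992), 1--24.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{Be} I. N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, \emph{Funct. Anal. Appl.} 6 (1972), 273--285.

\bibitem{BHM} J. L. Bourjaily, Y.-H. He, A. J. McLeod, M. von Hippel and M. Wilhelm, Traintracks through Calabi--Yau manifolds: scattering amplitudes beyond elliptic polylogarithms, \emph{Phys. Rev. Lett.} 121 (2018), 071603.

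\bibitem{CSSS} Y.-T. Chien, M. D. Schwartz, D. Simmons-Duffin and I. W. Stewart, Jet physics from static charges in AdS space, \emph{Phys. Rev. D} 85 (2012), 045010.

\bibitem{DDM} V. Del Duca, L. Dixon and F. Maltoni, New color decompositions for gauge amplitudes at tree and loop level, \emph{Nucl. Phys. B} 571 (2000), 51--70.

\bibitem{De23} P. Deligne, Th\'eorie de Hodge II, III, \emph{Publ. Math. IH\'ES} 40 (1971), 5--57; 44 (1974), 5--77.

\bibitem{DeK3} P. Deligne, La conjecture de Weil pour les surfaces K3, \emph{Invent. Math.} 15 (1972), 206--226.

\bibitem{De87} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete Groups in Geometry and Analysis}, Progr. Math. 67, Birkh\"auser, 1987, 1--19.

\bibitem{DFR} E. D'Hoker, D. Z. Freedman and L. Rastelli, AdS/CFT four-point functions: how to succeed at $z$-integrals without really trying, \emph{Nucl. Phys. B} 562 (1999), 395--411.

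\bibitem{DKL} C. Duhr, A. Klemm, F. Loebbert, C. Nega and F. Porkert, Yangian-invariant fishnet integrals in two dimensions as volumes of Calabi--Yau varieties, \emph{Phys. Rev. Lett.} 130 (2023), 041602.

\bibitem{DGSW} M. Dukes, E. Gardi, E. Steingr\'imsson and C. D. White, Web worlds, web-colouring matrices, and web-mixing matrices, \emph{J. Combin. Theory Ser. A} 120 (2013), 1012--1037.

\bibitem{FGHMW} G. Falcioni, E. Gardi, M. Harley, L. Magnea and C. D. White, Multiple gluon exchange webs, \emph{JHEP} 10 (2014), 010.

\bibitem{FNPY} A. Ferroglia, M. Neubert, B. D. Pecjak and L. L. Yang, Two-loop divergences of scattering amplitudes with massive partons, \emph{Phys. Rev. Lett.} 103 (2009), 201601.

\bibitem{FMW} H. Frellesvig, R. Morales and M. Wilhelm, Calabi--Yau meets gravity: a Calabi--Yau threefold at fifth post-Minkowskian order, \emph{Phys. Rev. Lett.} 132 (2024), 201602.

\bibitem{Ga} E. Gardi, From webs to polylogarithms, \emph{JHEP} 04 (2014), 044.

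\bibitem{GLM} E. Gardi, L. Lippstreu, A. J. McLeod, L. Walsh, Z. Zhu and E. Zunino, New analytic constraints for the soft anomalous dimension bootstrap at three loops, arXiv:2611.31168.

\bibitem{GSW1} E. Gardi, J. M. Smillie and C. D. White, On the renormalization of multiparton webs, \emph{JHEP} 09 (2011), 114.

\bibitem{GSW2} E. Gardi, J. M. Smillie and C. D. White, The non-Abelian exponentiation theorem for multiple Wilson lines, \emph{JHEP} 06 (2013), 088.

\bibitem{GZ} E. Gardi and Z. Zhu, Infrared singularities of multileg amplitudes with a massive particle at three loops, arXiv:2510.27567.

\bibitem{GGP} M. Gary, S. B. Giddings and J. Penedones, Local bulk S-matrix elements and conformal field theory singularities, \emph{Phys. Rev. D} 80 (2009), 085005.

\bibitem{HM} S. He and Y. Mo, A Laplacian bootstrap for the soft anomalous dimension, arXiv:2612.16883.

\bibitem{Ka1} M. Kashiwara, \emph{$D$-modules and Microlocal Calculus}, Transl. Math. Monogr. 217, Amer. Math. Soc., 2003.

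\bibitem{Ka2} M. Kashiwara, \emph{Systems of Microdifferential Equations}, Progr. Math. 34, Birkh\"auser, 1983.

\bibitem{Katz} N. M. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{MSZ} J. Maldacena, D. Simmons-Duffin and A. Zhiboedov, Looking for a bulk point, \emph{JHEP} 01 (2017), 013.

\bibitem{PS} M. van der Put and M. F. Singer, \emph{Galois Theory of Linear Differential Equations}, Springer, 2003.

\bibitem{SMJO} M. Sato, T. Miwa, M. Jimbo and T. Oshima, Holonomy structure of Landau singularities and Feynman integrals, \emph{Publ. RIMS} 12, Suppl. (1977), 387--439.

\bibitem{Sch} C. Schoen, Varieties dominated by product varieties, \emph{Internat. J. Math.} 7 (1996), 541--571.

\bibitem{Si} M. F. Singer, Solving homogeneous linear differential equations in terms of second order linear differential equations, \emph{Amer. J. Math.} 107 (1985), 663--696.

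\end{thebibliography}

\end{document}
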